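\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\e}{\mathrm e}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\m}{\mathfrak m}
\newcommand{\cc}{\mathsf c}
\newcommand{\sa}{\mathsf a}
\DeclareMathOperator{\card}{card}

\begin{document}

\title[Dimensions of conformal fractals for normal subgroups]{The Range of Dimensions of Conformal Fractals for Normal Subgroups of Free Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a conformal graph directed Markov system associated to a free group of rank $d\ge2$, we determine the set of Hausdorff dimensions of the radial limit sets of all non-trivial normal subgroups. Without any symmetry assumption, this set is an interval $(\delta_*,\delta]$, where $\delta$ is the dimension of the limit set and $\delta_*\le\delta/2$ is explicit. For reversible systems we have $\delta_*=\delta/2$, and the analogous statement holds inside each multifractal level set. It follows that every number in $(\sqrt{2d-1},2d-1]$ is the cogrowth of a group on $d$ generators, that every number in $(0,1]$ is the spectral radius of a Cayley graph, and that the exponents of the non-trivial normal subgroups of a Schottky group of exponent $\delta$ fill $(\delta/2,\delta]$.
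\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

This paper determines which Hausdorff dimensions occur among the conformal fractals that Jaerisch \cite{J} attached to the normal subgroups of a free group. Let $F$ be the free group with basis $B=\{g_1,\dots,g_d\}$, $d\ge2$. We identify its elements with reduced words, and we write $\Sigma$ for the shift space of infinite reduced words. Let $\Phi$ be a conformal graph directed Markov system associated to $F$ in the sense of \cite{J}, with coding map $\pi_\Phi$ and geometric potential $\zeta:\Sigma\to\R$. This potential is negative and H\"older continuous. For a normal subgroup $N$, let $\Lambda_{\rm r}(N)$ be the set of $\tau\in\Sigma$ that have infinitely many prefixes in a single coset of $N$.

For a H\"older continuous $\psi:\Sigma\to\R$ and $w\in F$, let $S_w\psi$ be the supremum of the $|w|$-th ergodic sum of $\psi$ over the cylinder of $w$. For $\beta\in\R$ we put
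\begin{align*}
t_N(\beta)&:=\inf\Bigl\{u:\sum_{w\in N}\e^{\beta S_w\psi+uS_w\zeta}<\infty\Bigr\},\\
t_*(\beta)&:=\inf\Bigl\{u:\sum_{w\in F}\e^{\beta(S_w\psi+S_{w^{-1}}\psi)+u(S_w\zeta+S_{w^{-1}}\zeta)}<\infty\Bigr\},
\end{align*}
and $t:=t_F$, $\delta_N:=t_N(0)$, $\delta:=t(0)$, $\delta_*:=t_*(0)$. By \cite[Theorem 1.1]{J}, every non-trivial normal subgroup satisfies
\begin{equation}\label{eq:dim}
\dim_H\pi_\Phi(\Lambda_{\rm r}(N))=\delta_N .
\end{equation}
The same theorem gives $\delta_N<\delta$ if $F/N$ is non-amenable. Under a symmetry assumption it also gives $\delta_N>\delta/2$, and $\delta_N=\delta$ if $F/N$ is amenable. Our first main result removes the symmetry assumption from the lower bound and shows that no further restriction on $\delta_N$ exists.

\begin{thm}\label{thm:A}
For every conformal graph directed Markov system $\Phi$ associated to $F$,
\[
\bigl\{\dim_H\pi_\Phi(\Lambda_{\rm r}(N)):\{1\}\ne N\lhd F\bigr\}=(\delta_*,\delta].
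\]
More generally, $\{t_N(\beta):\{1\}\neq N\lhd F\}=(t_*(\beta),t(\beta)]$ for every H\"older continuous $\psi$ and every $\beta\in\R$.
\end{thm}

The Cauchy--Schwarz inequality gives $\delta_*\le\delta/2$, and the ratio $\delta_*/\delta$ can be arbitrarily small. For example, let $\Phi$ consist of similarities, with ratio $r_1$ for the letters of $B$ and ratio $r_2$ for their inverses. Then $\delta\ge\log d/|\log r_1|$, whereas $\delta_*=\log(2d-1)/|\log r_1r_2|$.

We now turn to level sets. Let $\mathcal F(\alpha)$ be the set of points of $\Sigma$ at which the quotient of the ergodic sums of $\psi$ and $\zeta$ tends to $\alpha$. Let $[\alpha_-,\alpha_+]$ be the set of $\alpha$ with $\mathcal F(\alpha)\ne\varnothing$, and put
\[
\mathrm d_N(\alpha):=\dim_H\pi_\Phi\bigl(\Lambda_{\rm r}(N)\cap\mathcal F(\alpha)\bigr),\qquad \mathrm d(\alpha):=\dim_H\pi_\Phi(\mathcal F(\alpha)).
\]
We call $(\Phi,\psi)$ \emph{reversible} if $S_w\zeta-S_{w^{-1}}\zeta$ and $S_w\psi-S_{w^{-1}}\psi$ are bounded on $F$. In that case $t_*(\beta)=t(2\beta)/2$, and $(N,\Phi,\psi)$ is symmetric in the sense of \cite{J} for every $N$. Hence, by \cite[Theorem 1.2]{J}, for all non-trivial $N\lhd F$ and all $\alpha\in(\alpha_-,\alpha_+)=-t'(\R)$,
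\begin{equation}\label{eq:mf}
\mathrm d_N(\alpha)=\inf_{\beta\in\R}\bigl(t_N(\beta)+\alpha\beta\bigr)>0 .
\end{equation}

\begin{thm}\label{thm:B}
There is an increasing family $(N_s)_{0<s\le1}$ of non-trivial normal subgroups of $F$, depending only on $d$, with the following property. If $(\Phi,\psi)$ is reversible and $\alpha\in(\alpha_-,\alpha_+)$, then $s\mapsto\mathrm d_{N_s}(\alpha)$ is continuous and
\[
\{\mathrm d_{N_s}(\alpha):0<s\le1\}=\{\mathrm d_N(\alpha):\{1\}\ne N\lhd F\}=\bigl(\mathrm d(\alpha)/2,\ \mathrm d(\alpha)\bigr].
\]
\end{thm}

We do not determine the range of $\mathrm d_N(\alpha)$ for non-reversible pairs.

\subsection{Related results for cogrowth and for Kleinian groups}

The \emph{cogrowth} of $F/N$ is the exponential growth rate of $N$ in the word metric of $F$. For $N\neq\{1\}$ it lies in $(\sqrt{2d-1},2d-1]$ by work of Grigorchuk \cite{G} and Cohen \cite{C}. The spectral radius of the simple random walk on a $k$-regular Cayley graph lies in $[2\sqrt{k-1}/k,1]$ by Kesten \cite{K}; see \cite{GH} for a survey of problems on these invariants. Kassabov and Pak \cite{KP} proved that the spectral radius takes continuum many values, and that the set of values has no isolated point except possibly its minimum. For a construction of continuum many values by small cancellation, see Bodart and Osin \cite{BO}. It is recorded as open in \cite{KP} whether every number in $(0,1]$ is the spectral radius of a finitely generated group. The answer is affirmative.

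\begin{cor}\label{cor:cogrowth}
Every number in $(\sqrt{2d-1},2d-1]$ is the cogrowth of a quotient of $F$. For each $k\ge3$, every number in $[2\sqrt{k-1}/k,1]$ is the spectral radius of a $k$-regular Cayley graph.
\end{cor}

For a non-trivial normal subgroup $N$ of a non-elementary Kleinian group $G$, the exponents of convergence satisfy $\delta(N)\ge\delta(G)/2$ by Falk and Stratmann \cite{FS}. The inequality is strict if $G$ is of divergence type, by Roblin \cite{R}. Exponents approaching the lower bound were constructed in \cite{BMT} for certain Fuchsian groups, and in \cite{JM} for free groups with a word metric. The case of equality $\delta(N)=\delta(G)$ is governed by amenability \cite{Br,St}, and its counterpart without symmetry is treated in \cite{DS}. Bounds involving a symmetrised potential appear in other settings in \cite{PPS,DOT}.

For \emph{arbitrary} subgroups of a convex cocompact free group, Coulon, Louvaris, Wise and Yehuda \cite{CLWY} showed that the exponents fill $[0,\delta(G)]$; see also \cite{LWY,T}. We obtain the corresponding statement for normal subgroups.

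\begin{cor}\label{cor:schottky}
Let $G$ be a convex cocompact Kleinian group which is free of rank at least two. The exponents of convergence of its non-trivial normal subgroups form the interval $(\delta(G)/2,\delta(G)]$.
\end{cor}

\subsection{Plan of the paper}

Section \ref{sec:pressure} restates the problem in terms of pressure. Section \ref{sec:mark} constructs quotients of $F$ from free products of two finite groups. They are modelled on the familiar approximation of lamplighter groups by virtually free groups. Their main property, Lemma \ref{lem:select}, is a variant of the centroid argument for Haagerup's inequality \cite{H,Sa}.

In Section \ref{sec:chain} we show that a diagonal product of many such quotients, each almost amenable, can have almost the same spectral radius as $F$. Adding the factors one at a time gives small steps, and iterating gives a continuous chain of normal subgroups. This settles the symmetric case. The use of diagonal products with almost amenable groups to perturb an invariant comes from \cite{KP,TZ}.

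Section \ref{sec:nonsym} treats the non-symmetric case by means of central extensions. One step there uses the edge subdivision argument of \cite{CLWY,T}. The main results are deduced in Section \ref{sec:proof}.

\section{Thermodynamic Formalism for Subgroups}\label{sec:pressure}

We call $f:F\to\R$ \emph{quasi-additive} if there is $D\geq0$ such that $|f(uv)-f(u)-f(v)|\le D$ whenever the word $uv$ is reduced. Then $|f(w)|\le C(|w|+1)$ for some $C$. Homomorphisms and the word length are quasi-additive. By bounded distortion, so is $w\mapsto S_w\psi$ for H\"older continuous $\psi$. We write $\check f(w):=f(w^{-1})$, and for a subgroup $H$ we put
\[
Z_n(f,H):=\sum_{w\in H,\,|w|=n}\e^{f(w)},\qquad P(f,H):=\limsup_{n\to\infty}\frac1n\log Z_n(f,H).
\]
Thus $P(f,H)$ is the infimum of all $v$ for which $\sum_{w\in H}\e^{f(w)-v|w|}$ converges. Finally, let
\[
P(f):=P(f,F),\qquad P_*(f):=\tfrac12P(f+\check f).
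\]
Subtracting $v|\cdot|$ from $f$ lowers all these pressures by $v$. Theorem \ref{thm:A} will follow from the next statement.

\begin{thm}\label{thm:P}
If $f$ is quasi-additive, then $\{P(f,N):\{1\}\ne N\lhd F\}=(P_*(f),P(f)]$.
\end{thm}

\subsection{Connectors}

Let $N\lhd F$ contain a cyclically reduced word $r\ne1$, and put $\kappa:=|r|+4$. Since there are at least four letters, for any reduced words $u,v$ we can choose letters $b,b'$ such that $uzv$ is reduced, where $z:=bb'r(bb')^{-1}\in N$. We call $z$ a \emph{connector}. It has length $\kappa$, and its first letter differs from the first letter of $v$. There is a constant $C_r$, depending only on $f$ and $r$, with $f(uzv)\ge f(u)+f(v)-C_r$.

\begin{lem}\label{lem:basic}
Let $f$ be quasi-additive and $\{1\}\ne N\lhd F$.
\begin{enumerate}
\item $P(f,N)$ is the supremum of $P(f,H)$ over the finitely generated subgroups $H\subset N$. In particular, $P(f,\bigcup N_j)=\sup P(f,N_j)$ for increasing sequences of normal subgroups.
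\item $P_*(f)<P(f,N)\le P(f)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $H$ be generated by the connectors and the words of length $n$ in $N$. Joining such words by connectors gives $(n+\kappa)P(f,H)\ge\log Z_n(f,N)-C_r$. Now let $n\to\infty$.

(2) We may assume that $P_*(f)=0$. The sequence $\e^{2D}Z_n(f+\check f,F)$ is submultiplicative, so it is at least $1$. Take $u$ of length $n$ and $J\subset\{1,\dots,n-1\}$. Insert a connector after the $i$-th letter of $u$ for each $i\in J$, and then append a connector and $u^{-1}$. We obtain a reduced word in $N$ of length at most $(2+\kappa)n$. Its last $n$ letters determine $u$, and comparing it with $u$ from the left determines $J$. The value of $f$ on it is at least $f(u)+\check f(u)-C(1+\card J)$. So these words have total weight at least a constant times $(1+\e^{-C})^{n}$, and $P(f,N)>0$.
\end{proof}

Let $\{1\}\ne T\lhd F$. A homomorphism $\chi:T\to\Z^m$ is \emph{admissible} if it is invariant under conjugation by $F$ and $|\chi(w)|\le C|w|$ for some $C$. Its kernel contains $[T,T]$, so it is a non-trivial normal subgroup of $F$. The next lemma is a version of a standard formula for abelian extensions (compare \cite{DS}).

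\begin{lem}\label{lem:legendre}
Let $\chi:T\to\Z^m$ be admissible with image of rank $m$. Then $p(x):=P(f+\langle x,\chi\rangle,T)$ is a finite convex function on $\R^m$, it tends to $\infty$ as $|x|\to\infty$, and $\min p=P(f,\ker\chi)$.
\end{lem}

\begin{proof}
We use connectors from $\ker\chi$. Clearly $P(f,\ker\chi)\le p<\infty$, and $p$ is convex by H\"older's inequality. Joining copies of a single $w\in T$ gives $(|w|+\kappa)p(x)\ge f(w)+\langle x,\chi(w)\rangle-C_r$. Hence $p(x)\to\infty$.

Assume that $P(f,\ker\chi)=0$. Let $Z(n,\xi)$ be the sum of $\e^{f(w)}$ over all $w\in T$ with $|w|=n$ and $\chi(w)=\xi$. When it is non-zero, put $u(n,\xi):=\log Z(n,\xi)-C_r$. Suppose that $\sum k_i\xi_i=0$ with $k_i\in\N$. Joining $jk_i$ words of each type $(n_i,\xi_i)$ and letting $j\to\infty$, we find that $\sum k_iu(n_i,\xi_i)\le0$. By approximation this also holds for real $k_i\ge0$. Therefore
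\[
\gamma(\xi):=\sup\Bigl\{\sum k_iu(n_i,\xi_i):k_i\ge0,\ \sum k_i\xi_i=\xi\Bigr\}
\]
is superadditive and positively homogeneous, with $\gamma(0)=0$. By the rank assumption $\gamma>-\infty$ on $\R^m$, so $\gamma$ is finite and concave. Hence it has a linear majorant $-\langle x,\cdot\rangle$. Then $Z(n,\xi)\e^{\langle x,\xi\rangle}\le\e^{C_r}$. Only $O(n^m)$ values of $\xi$ occur for given $n$, so $p(x)\le0$.
\end{proof}

\subsection{Operator norms}

A \emph{weight} is a finitely supported function $\mu:F\to[0,\infty)$. For $N\lhd F$, let $\|\mu\|_N$ be the norm of the operator $\xi\mapsto\sum_v\mu(v)\xi(\,\cdot\,v)$ on $\ell^2(F/N)$. It suffices to test this norm on non-negative vectors, and $F/N$ may be replaced by any right $F$-set all of whose stabilisers equal $N$. We have the standard relations
\begin{equation}\label{eq:norm}
\mu^{*j}(gN)\le\|\mu\|_N^j,\qquad\|\mu\|_N=\lim_{j\to\infty}\bigl((\check\mu*\mu)^{*j}(N)\bigr)^{1/2j}.
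\end{equation}
In particular, $\|\mu\|_N$ increases with $N$.

Let $\Xi$ be a non-negative unit vector on an $F$-set all of whose stabilisers equal $M$. Taking tensor products of test vectors with $\Xi$ shows that, for every $N\lhd F$,
\begin{equation}\label{eq:tensor}
\|\mu\|_{N\cap M}\ge\|\mu\|_N\cdot\min_{\mu(v)>0}\langle\Xi(\,\cdot\,v),\Xi\rangle .
\end{equation}

\section{Extensions by Free Products of Finite Groups}\label{sec:mark}

Let $Q$ be a finite group with a homomorphism $F\to Q$, $w\mapsto\bar w$. We regard $(q,b)\in Q\times B$ as an edge labelled $b$ from $q$ to $q\bar b$, so that a word and a starting vertex determine a path. A \emph{marking} is a triple $\m=(Q,E_0,E_1)$, where $E_0$ and $E_1$ are disjoint sets of edges. It \emph{detects} a reduced word $w$ if the path labelled $w$ from $1$ crosses an edge of $E_0$ and an edge of $E_1$. A set $Y\subset Q$ is \emph{confined} if for each $g\in Q$ there is $i(g)\in\{0,1\}$ such that no edge of $E_{1-i(g)}$ has both endpoints in $gY$.

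Given $L\in\N$, fix a finite quotient $F\to\hat Q$, $w\mapsto\hat w$, which is injective on the words of length at most $2L$. Let $A_0$ and $A_1$ be two copies of the group of subsets of $\hat Q\times B$ under symmetric difference, and put $A:=A_0*A_1$. The \emph{syllables} of an element of $A$ are the factors of its normal form. Each syllable is a set of edges of $\hat Q$ and is its own inverse.

For $q\in Q$, $\hat q\in\hat Q$ and $w\in F$ we define $\cc(q,\hat q,w)\in A$ as follows. Start with $1\in A$, and follow $w$ simultaneously from $q$ and from $\hat q$. Whenever the first path crosses an edge of $E_i$, in either direction, multiply on the right by $\{\hat e\}\in A_i$, where $\hat e$ is the edge which the second path crosses at that moment. Then $F$ acts on $\Omega(\m,L):=Q\times\hat Q\times A^Q$ by
\[
\bigl(q,\hat q,(\sa_g)_{g\in Q}\bigr)w:=\bigl(q\bar w,\ \hat q\hat w,\ (\sa_g\,\cc(gq,\hat q,w))_{g\in Q}\bigr).
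\]
If $w$ is reduced and $|w|\le L$, then the edges $\hat e$ are distinct. So no cancellation occurs in $\cc(q,\hat q,w)$, and its syllables are the maximal runs of factors from the same $A_i$.

\begin{lem}\label{lem:mark}
All stabilisers in $\Omega(\m,L)$ equal one normal subgroup $M=M(\m,L)$, and a subgroup of finite index in $F/M$ embeds in $A^Q$. Moreover, the following holds for a confined set $Y$.
\begin{enumerate}
\item If the paths from $1$ labelled by the elements of a subgroup $H$ stay in $Y$, then $H\cap M$ has finite index in $H$.
\item For each non-negative unit vector $\xi\in\ell^2(Q)$ supported in $Y$ there is a non-negative unit vector $\Xi\in\ell^2(\Omega(\m,L))$ with $\langle\Xi(\,\cdot\,b),\Xi\rangle=\langle\xi(\,\cdot\,\bar b),\xi\rangle$ for all $b\in B$.
\end{enumerate}
\end{lem}

\begin{proof}
A word $w$ fixes $(q,\hat q,(\sa_g))$ if and only if $\bar w=1$, $\hat w=1$ and $\cc(g,\hat q,w)=1$ for all $g\in Q$. Left translation by $\hat q$ induces an automorphism of $A$ taking $\cc(g,1,w)$ to $\cc(g,\hat q,w)$. So this condition does not depend on the point. On $\{w:\bar w=1,\hat w=1\}$, the map $w\mapsto(\cc(g,1,w))_g$ is a homomorphism with kernel $M$.

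Along a path in $Y$, the coordinate $\sa_g$ is only multiplied by elements of $A_{i(g)}$. In (1), the $H$-orbit of $(1,1,(1)_g)$ is therefore finite. In (2), we normalise the tensor product of $\xi$ with the indicator function of $\hat Q\times\prod_gA_{i(g)}$.
\end{proof}

In the next lemma it is essential that $C_0$ does not depend on $L$.

\begin{lem}\label{lem:select}
Let $\m_1,\dots,\m_r$ be markings and $\ell\in\N$. There is a constant $C_0$ such that, for every $L\ge\ell$ and every $x\in\Omega:=\prod_j\Omega(\m_j,L)$, there is a set $\D(x)\subset F$ with at most $C_0L^2$ elements, and these sets have the following property.

Let $v=u_1\cdots u_mu'$ be a reduced word with $|v|\le L$, $|u_k|=\ell$ and $|u'|<\ell$. Then there are $0\le i\le j\le m$ such that
\[
u_1\cdots u_i\in\D(x),\qquad u_1\cdots u_j\in v\D(xv),
\]
and none of $u_{i+1},\dots,u_j$ is detected by any of the markings.
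\end{lem}

\begin{proof}
Consider a factor $(q,\hat q,(\sa_g))$ of $x$ and one of its coordinates $\sa_g$. Among the last $L$ syllables of $\sa_g$, take those which contain at most $L$ edges. For each edge $(\hat y,b)$ in such a syllable, record the word $u$ with $|u|\le L$ and $\hat q\hat u=\hat y$, if there is one; it is unique. Let $\D_0(x)$ consist of $1$ and the words recorded for all factors and coordinates. Let $\D(x)$ be the set of products of an element of $\D_0(x)$ and a word of length at most $\ell$. The number of coordinates does not depend on $L$, so $\card\D(x)\le C_0L^2$.

Put $v_k:=u_1\cdots u_k$. We claim that if $u_k$ is detected, then $v_{k-1}$ and $v_k$ both lie in $\D(x)$ or both lie in $v\D(xv)$. Take a factor whose marking detects $u_k$, and let $g:=(q\bar v_{k-1})^{-1}$. Passing from $x$ to $xv$ multiplies $\sa_g$ by $\cc:=\cc(gq,\hat q,v)$. This element has at most $L$ syllables, each with at most $L$ edges. When the product $\sa_g\cc$ is reduced, an initial run of syllables of $\cc$ cancels, at most one syllable merges, and the others survive. So every syllable of $\cc$, with at most one exception, is among the last $L$ syllables of $\sa_g$ or of $\sa_g\cc$.

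By the choice of $g$, the subword $u_k$ contributes edges to two different syllables of $\cc$. One of these is not the exception. Hence some prefix of $v$ between $v_{k-1}$ and $v_k$ lies in $\D_0(x)\cup v\D_0(xv)$, which proves the claim.

We have $v_0\in\D(x)$ and $v_m\in v\D(xv)$. Let $j$ be the least index with $v_j\in v\D(xv)$, and let $i\le j$ be the largest index with $v_i\in\D(x)$. By the claim, no $u_k$ with $i<k\le j$ is detected.
\end{proof}

We next show that a long word can be detected by an almost amenable quotient.

\begin{lem}\label{lem:amen}
Every reduced word $w$ of length $\ell\ge4$ is detected by a marking $\m_w=(Q,E_0,E_1)$ which admits a non-negative unit vector $\xi\in\ell^2(Q)$ with confined support such that
\[
\langle\xi(\,\cdot\,\bar b),\xi\rangle\ge\Bigl(\cos\frac{\pi}{\ell-1}\Bigr)^{\ell}=:1-\epsilon_\ell\qquad\text{for all }b\in B.
\]
Note that $\epsilon_\ell\to0$ as $\ell\to\infty$.
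\end{lem}

\begin{proof}
Take a finite quotient $Q_0$ of $F$ in which the path $\pi_w$ labelled $w$ from $1$ has distinct vertices. For $g\in Q_0$ and $u\in F$, let $\Theta_u(g)\in\Z/2\ell\Z$ be the number of crossings of edges of $\pi_w$ by the path labelled $u$ from $g$, counted with sign according to the direction of $\pi_w$. Let $Q$ be the wreath product $(\Z/2\ell\Z)^{Q_0}\rtimes Q_0$, with multiplication
\[
(\Theta,q)(\Theta',q')=(\Theta+\Theta'(\,\cdot\,q),qq').
\]
Pairing $\Theta_u$ with the image of $u$ in $Q_0$ defines a homomorphism $F\to Q$.

Call $\Theta(1)$ the \emph{level} of $(\Theta,q)$. Let $E_0$ be the set of edges whose endpoints have levels in $\{0,1\}$, and $E_1$ the set of edges whose endpoints have levels in $\{\ell-1,\ell\}$. The prefix of $w$ of length $j$ has level $j$, so $w$ is detected.

Let $\phi\in\ell^2(\Z/2\ell\Z)$ be the unit vector which is proportional to $\sin(\pi j/(\ell-1))$ for $1\le j\le\ell-2$ and vanishes elsewhere. Then $\langle\phi(\cdot\pm1),\phi\rangle=\cos(\pi/(\ell-1))$. Put
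\[
\xi(\Theta,q):=(\card Q_0)^{-1/2}\prod_{g\in Q_0}\phi(\Theta(g)).
\]
On a left translate of the support of $\xi$, the level takes only $\ell-2$ consecutive values. These cannot meet both $\{0,1\}$ and $\{\ell-1,\ell\}$, so the support is confined. Right multiplication by $\bar b$ changes at most $\ell$ values of $\Theta$, each by $\pm1$. This gives the estimate.
\end{proof}

\section{A Continuous Chain of Normal Subgroups}\label{sec:chain}

Let $\mathcal C$ be the class of normal subgroups $N\lhd F$ such that a subgroup of finite index in $F/N$ embeds in a direct product of finitely many finitely generated free groups. This class contains $\{1\}$ and $F$ and is closed under finite intersections. It contains every $M(\m,L)$, because $A$ is virtually free.

Every finitely generated free group embeds in $F$, and a group with a subgroup $G_0$ of index $n$ embeds in $G_0\wr S_n$. Hence each $N\in\mathcal C$ is the kernel of a homomorphism from $F$ to $F\wr S_k=F^k\rtimes S_k$, for some $k$.

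We say that normal subgroups $N\subset N'$ are \emph{$n$-close} if $\|\mu\|_{N'}\le(1+1/n)\|\mu\|_N$ for all weights $\mu$ supported on words of length at most $n$.

\begin{prop}\label{prop:subdiv}
Let $N\subset N'$ belong to $\mathcal C$ and let $n\in\N$. Then there is a finite increasing chain in $\mathcal C$ from $N$ to $N'$ whose consecutive terms are $n$-close.
\end{prop}

\begin{proof}
Let $\theta:F\to G:=F\wr S_k$ have kernel $N$. Choose $R\ge1$ such that all coordinates of $\theta(v)$ have length at most $R$ whenever $|v|\le n$. For $M\lhd F$ put $M^\theta:=\theta^{-1}(M^k)\supset N$. If $M\in\mathcal C$, then $M^\theta\in\mathcal C$, since $F/M^\theta$ embeds in $(F/M)\wr S_k$.

If $\Omega$ is an $F$-set with all stabilisers equal to $M$, then $G$ acts on $\Omega^k\times S_k$ by
\begin{equation}\label{eq:wr}
((x_i),\sigma)\,\mathbf v:=((x_iv_i),\sigma'),\qquad\text{where }\sigma\mathbf v=(v_i)\sigma'\text{ in }G .
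\end{equation}
The resulting action of $F$ has all stabilisers equal to $M^\theta$.

Fix $\ell\geq4$ so large that $R^2\epsilon_\ell<1$ and $(1-R^2\epsilon_\ell)^k\ge(1+1/n)^{-1}$. List the reduced words of length $\ell$ as $w_1,\dots,w_r$. With the markings of Lemma \ref{lem:amen} and a number $L$ to be chosen, put $M_j:=M(\m_{w_j},L)$ and $M:=\bigcap_jM_j$. Consider the chain
\[
N'\supset N'\cap M_1^\theta\supset N'\cap M_1^\theta\cap M_2^\theta\supset\dots\supset N'\cap M^\theta\supset N.
\]

\emph{All steps except the last.} Lemmas \ref{lem:amen} and \ref{lem:mark}(2) give a non-negative unit vector $\Xi$ on $\Omega(\m_{w_j},L)$ with $\|\Xi(\,\cdot\,b)-\Xi\|^2\le2\epsilon_\ell$ for $b\in B$. By the triangle inequality, $\langle\Xi(\,\cdot\,u),\Xi\rangle\ge1-R^2\epsilon_\ell$ for $|u|\le R$. Apply \eqref{eq:tensor} to the tensor product of $k$ copies of $\Xi$ and the constant unit vector on $S_k$. It follows that $N''\cap M_j^\theta$ and $N''$ are $n$-close for every $N''\lhd F$, whatever the value of $L$.

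\emph{The last step.} Let $\Omega$ and $\D$ be as in Lemma \ref{lem:select}. Every word of length $\ell$ is detected, so that lemma gives $\D(x)\cap v\D(xv)\ne\varnothing$ for $|v|\le L$. For $\mathbf x=((x_i),\sigma)\in\Omega^k\times S_k$, put $\mathbf D(\mathbf x):=\sigma^{-1}\prod_i\D(x_i)\subset G$. In the notation of \eqref{eq:wr} we have $\mathbf v\mathbf D(\mathbf x\mathbf v)=\sigma^{-1}\prod_iv_i\D(x_iv_i)$. This set meets $\mathbf D(\mathbf x)$ if all coordinates of $\mathbf v$ have length at most $L$.

The group $G$ acts freely on $(\Omega^k\times S_k)\times G$ by $(\mathbf x,\mathbf u)\mathbf v:=(\mathbf x\mathbf v,\mathbf v^{-1}\mathbf u)$. So $F$ acts on this set with all stabilisers equal to $N$. For a non-negative vector $\xi$ on $\Omega^k\times S_k$, let $\tilde\xi(\mathbf x,\mathbf u):=\xi(\mathbf x)$ if $\mathbf u\in\mathbf D(\mathbf x)$, and $\tilde\xi(\mathbf x,\mathbf u):=0$ otherwise. For $\mathbf v$ as above and non-negative $\xi,\xi'$ we obtain
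\[
\|\tilde\xi\|^2\le(C_0L^2)^k\|\xi\|^2,\qquad\langle\tilde\xi(\,\cdot\,\mathbf v),\tilde\xi'\rangle\ge\langle\xi(\,\cdot\,\mathbf v),\xi'\rangle .
\]
Hence $\|\nu\|_{M^\theta}\le(C_0L^2)^k\|\nu\|_N$ for every weight $\nu$ such that the $\theta$-image of its support has coordinates of length at most $L$.

Now let $L:=2pR\ge\ell$ with $p\in\N$, and let $\mu$ be supported on words of length at most $n$. Taking $\nu=(\check\mu*\mu)^{*p}$ gives
\[
\|\mu\|_{N'\cap M^\theta}\le\|\mu\|_{M^\theta}\le(4C_0p^2R^2)^{k/2p}\|\mu\|_N .
\]
Since $C_0$ does not depend on $p$, the last step is $n$-close when $p$ is large.
\end{proof}

\begin{thm}\label{thm:chain}
For each $N_0\in\mathcal C$ there is an increasing family $(N_s)_{0\le s\le1}$ of normal subgroups, starting at $N_0$ and with $N_1=F$, such that $s\mapsto\|\mu\|_{N_s}$ is continuous for every weight $\mu$. If $N_0=\{1\}$, we can arrange that $N_s\ne\{1\}$ for $s>0$.
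\end{thm}

\begin{proof}
Applying Proposition \ref{prop:subdiv} repeatedly, we obtain finite sets $\{0,1\}\subset J_1\subset J_2\subset\dots\subset[0,1]$ and an increasing family $N_s\in\mathcal C$, $s\in\bigcup J_n$, such that consecutive points of $J_n$ carry $n$-close subgroups. For any other $s$, let $N_s$ be the union of the $N_{s'}$ with $s'\in\bigcup J_n$ and $s'<s$. Let $\mu$ be supported on words of length at most $n$. By monotonicity, $\|\mu\|_{N_s}$ varies by a factor of at most $1+1/n$ on each closed interval between consecutive points of $J_n$. As $n$ can be arbitrarily large, this proves continuity.

If $N_0=\{1\}$, let $s_0:=\sup\{s:N_s=\{1\}\}$. By continuity, $\|\mu\|_{N_{s_0}}=\|\mu\|_{\{1\}}$ for all $\mu$. Since $F$ is non-amenable, $s_0<1$. Replace $N_{s_0}$ by $\{1\}$ and rescale $[s_0,1]$.
\end{proof}

\begin{prop}\label{prop:sym}
Let $(N_s)$ be the family of Theorem \ref{thm:chain} with $N_0=\{1\}$. If $f$ is quasi-additive and $f-\check f$ is bounded, then $s\mapsto P(f,N_s)$ is continuous on $(0,1]$ and tends to $P_*(f)$ as $s\to0$.
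\end{prop}

\begin{proof}
We may assume that $f=\check f$. Let $\mu_L$ be the restriction of $\e^f$ to the words of length $L$. Cutting the words of a normal subgroup $N$ into blocks of length $L$ and using \eqref{eq:norm}, we get
\begin{equation}\label{eq:up}
LP(f,N)\le\log\|\mu_L\|_N+D .
\end{equation}
Conversely, take $2j$ words of length $L$ whose product lies in $N$, and join them by connectors. This produces reduced words in $N$ injectively. Since $\mu_L=\check\mu_L$, \eqref{eq:norm} gives
\[
(L+\kappa)P(f,N)\ge\log\|\mu_L\|_N-C_r .
\]
For $s\ge s_0>0$ we can use one word $r\in N_{s_0}$, and $P(f,N_s)$ is bounded by Lemma \ref{lem:basic}(2). So on $[s_0,1]$ the function $P(f,N_s)$ is the uniform limit of the continuous functions $L^{-1}\log\|\mu_L\|_{N_s}$.

Haagerup's inequality \cite{H} states that $\|\mu\|_{\{1\}}\le(L+1)\|\mu\|_2$ if $\mu$ is supported on words of length $L$. With \eqref{eq:up} it gives
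\[
\limsup_{s\to0}P(f,N_s)\le L^{-1}\bigl(\tfrac12\log Z_L(2f,F)+\log(L+1)+D\bigr).
\]
The right-hand side tends to $P_*(f)$ as $L\to\infty$. Lemma \ref{lem:basic}(2) gives the opposite inequality.
\end{proof}

\section{Potentials without Symmetry}\label{sec:nonsym}

\subsection{Making a subgroup finite}

A \emph{core graph} is a finite connected graph $\Gamma$ with oriented edges labelled by $B$, with the following properties: two edges with the same label never share their origin or their terminus, every vertex has degree at least two, and $\Gamma$ is not a cycle. We identify $\pi_1(\Gamma,o)$ with the subgroup of labels of closed paths at $o$. Every finitely generated non-cyclic subgroup of $F$ is conjugate to such a subgroup \cite{Sta}. A word is \emph{readable} if it labels a path in $\Gamma$.

Every reduced path extends to a reduced closed path at $o$ by adding a bounded number of edges. So $P(f,\Gamma):=P(f,\pi_1(\Gamma,o))$ can also be computed by summing over all reduced paths in $\Gamma$. In particular, it does not change under finite covers. Conjugation does not change pressure either. Thus a finitely generated non-cyclic subgroup has the same pressure as its subgroups of finite index.

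\begin{prop}\label{prop:fill}
Let $f$ be quasi-additive, $\Gamma$ a core graph, $H=\pi_1(\Gamma,o)$ and $\epsilon>0$. Then there is $M\lhd F$ such that $H\cap M$ has finite index in $H$ and
\[
P(f,M)\le\max\{P_*(f),P(f,\Gamma)\}+\epsilon .
\]
\end{prop}

\begin{proof}
\emph{The construction.} Fix $\ell\ge2$. The Schreier graph of $H$ consists of $\Gamma$ with trees attached. Take the $\ell$-neighbourhood of $\Gamma$ in it, and extend the partial permutations defined by the generators to permutations of its vertices. In the resulting finite $F$-set, a reduced word of length $\ell$ which leads from a vertex of $\Gamma$ to a vertex of $\Gamma$ is readable. Let $Q$ be a finite quotient of $F$ through which this action factors and which is injective on words of length at most $\ell$. Put $Y:=\{q\in Q:oq\in\Gamma\}$.

For each unreadable reduced word $w$ of length $\ell$, let $\pi_w$ be the path labelled $w$ from $1\in Q$. Define a marking $\m_w$ by letting $E_0$ consist of the first edge of $\pi_w$ and $E_1$ of the last. It detects $w$. If $1,\bar w\in gY$, then $w$ leads from $og^{-1}\in\Gamma$ into $\Gamma$, which is impossible. So $Y$ is confined.

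Let $L:=n\ell$ and $M:=\bigcap_wM(\m_w,L)$. By Lemma \ref{lem:mark}(1), $H\cap M$ has finite index in $H$. Below, $C_\ell$ denotes constants which do not depend on $n$.

\emph{Unreadable words are balanced.} Let $\#_w(v)$ be the number of occurrences of $w$ as a subword of $v$. We claim that for every unreadable $w$ of length $\ell$,
\begin{equation}\label{eq:bal}
|\#_w(\omega)-\#_{w^{-1}}(\omega)|\le C_\ell(|\omega|/L+1)\qquad\text{for all }\omega\in M .
\end{equation}
We use a counting quasimorphism in the style of Brooks. For $x\in A_0$ and $y\in A_1$, put $\varepsilon(x,y):=1$ if some path labelled $w$ in $\hat Q$ has its first edge in $x$ and its last edge in $y$. Otherwise put $\varepsilon(x,y):=0$. Let $\varepsilon(y,x):=-\varepsilon(x,y)$. For $\sa\in A$, let $\vartheta(\sa)$ be the sum of $\varepsilon$ over all pairs of consecutive syllables of $\sa$. Then $\vartheta(\sa^{-1})=-\vartheta(\sa)$, and reduction to normal form gives $|\vartheta(\sa\sa')-\vartheta(\sa)-\vartheta(\sa')|\le6$.

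Let $v$ be reduced with $|v|\le L$. A passage of the path labelled $v$ from $q$ through $\pi_w$ produces two consecutive syllables of $\cc(q,\hat q,v)$. They contribute $1$ to $\vartheta$ if the passage is forward and $-1$ if it is backward. Every non-zero contribution arises in this way. Indeed, by the choice of $\hat Q$, if the path labelled $v$ in $\hat Q$ contains both end edges of a path labelled $w$, then it contains that whole path. Summing over $g\in Q$ gives
\[
\sum_{g\in Q}\vartheta(\cc(gq,\hat q,v))=\#_w(v)-\#_{w^{-1}}(v).
\]
Now cut $\omega\in M$ into at most $|\omega|/L+1$ pieces of length at most $L$. For each $g$, the product of the corresponding elements $\cc$ is trivial. Each cut destroys fewer than $\ell$ occurrences of $w^{\pm1}$. This proves \eqref{eq:bal}.

\emph{Reduction to an operator norm.} For $|u|=\ell$, put $\nu(u):=\e^{f(u)}$ if $u$ is readable, and $\nu(u):=\e^{(f(u)+\check f(u))/2}$ otherwise. The function $f-\log\nu$ vanishes on readable words and changes sign under inversion. So \eqref{eq:bal} gives
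\[
\sum_{|u|=\ell}\#_u(\omega)\bigl(f(u)-\log\nu(u)\bigr)\le C_\ell(|\omega|/L+1)\qquad\text{for }\omega\in M.
\]
Sort the occurrences by their position modulo $\ell$, and choose the class with the smallest sum. This gives a decomposition $\omega=u'u_1\cdots u_mu''$ with $|u_i|=\ell$ and $|u'|,|u''|<\ell$ such that
\[
f(\omega)\le\sum_i\log\nu(u_i)+D|\omega|/\ell+C_\ell(|\omega|/L+1).
\]
For reduced words $u_1\cdots u_n$ of length $L$, put $\mu(u_1\cdots u_n):=\prod_i\nu(u_i)$. Grouping the blocks $n$ at a time and using \eqref{eq:norm}, we obtain
\begin{equation}\label{eq:fill}
P(f,M)\le L^{-1}\log\|\mu\|_M+D/\ell+C_\ell/L .
\end{equation}

\emph{The norm of $\mu$.} Let $\Omega$ and $\D$ be given by Lemma \ref{lem:select}, and let $\xi,\xi'$ be non-negative unit vectors on $\Omega$. For each $x$, every $v$ of length $L$ splits as $v=v_1v_2v_3$ into $n_1$, $n_2$ and $n_3$ blocks, where $v_1\in\D(x)$, $v_3^{-1}\in\D(xv)$, and all blocks of $v_2$ are readable. Extend $\mu$ multiplicatively to words with fewer blocks. For fixed $(n_1,n_2,n_3)$, the contribution to $\sum_{x,v}\mu(v)\xi'(x)\xi(xv)$ is at most $\sum_{v_2}\mu(v_2)\sum_y\Xi'(y)\Xi(yv_2)$, where
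\[
\Xi'(y):=\sum_{v_1:\ v_1\in\D(yv_1^{-1})}\mu(v_1)\xi'(yv_1^{-1}),\qquad
\Xi(y):=\sum_{v_3:\ v_3^{-1}\in\D(yv_3)}\mu(v_3)\xi(yv_3).
\]
By the Cauchy--Schwarz inequality,
\[
\|\Xi'\|^2\le\|\nu\|_2^{2n_1}\sum_x\card\D(x)\,\xi'(x)^2\le C_0L^2\|\nu\|_2^{2n_1},
\]
and likewise for $\Xi$. Let $W_\ell$ be the sum of $\e^{f(u)}$ over the readable words of length $\ell$. Then $\sum_{v_2}\mu(v_2)\le W_\ell^{n_2}$ and $\|\nu\|_2\le Z_\ell(f+\check f,F)^{1/2}+W_\ell$. Hence
\[
\|\mu\|_M\le(n+1)^2C_0L^2\bigl(Z_\ell(f+\check f,F)^{1/2}+W_\ell\bigr)^n .
\]
Insert this in \eqref{eq:fill}, and choose first $\ell$ and then $n$ large.
\end{proof}

\subsection{Reaching a prescribed pressure}

The rest of this section proves the following statement.

\begin{prop}\label{prop:nonsym}
Let $f$ be quasi-additive with $f-\check f$ unbounded, and suppose that $P_*(f)<0<P(f)$. Then $P(f,N)=0$ for some non-trivial normal subgroup $N$.
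\end{prop}

We first find a subgroup of non-negative pressure on which one linear constraint makes the pressure negative. We then relax the constraint with the help of infinitely many further homomorphisms.

We use standard facts about homogeneous quasimorphisms \cite[Chapter 2]{Cal}. They are invariant under conjugation, and they are bounded by their defect on commutators. They vanish on any subgroup on which they are bounded, and if this subgroup is normal they descend to the quotient. On amenable groups they are homomorphisms.

Put $\bar f(w):=\lim f(w^n)/n$. This function is invariant under conjugation, and $|f(w)-\bar f(w)|\le D$ if $w$ is cyclically reduced. The function $f-\check f$ is an unbounded quasimorphism. So its homogenisation $\mathsf q(w):=\bar f(w)-\bar f(w^{-1})$ is non-zero. Let $\Delta$ be the defect of $\mathsf q$.

\subsubsection*{Step 1: choice of coordinates}
Apply Lemma \ref{lem:legendre} to $T=F$ and the exponent sums of $g_1$ and $g_2$. The set $\{p\le0\}\subset\R^2$ is compact and convex and does not contain $0$. So infinitely many rational lines through $0$ avoid it. By the case $m=1$ of the same lemma, there is a surjective homomorphism $h:F\to\Z$ such that $K:=\ker h$ satisfies $P(f,K)>0$ and $\mathsf q\notin\R h$. Choose a basis $b_1,\dots,b_d$ of $F$ with $h(b_1)=1$ and $h(b_j)=0$ for $j\ge2$. Reduced words and lengths will still refer to $B$.

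Call $w$ \emph{contracting} if $\bar f(w)<0$ and $\bar f(w^{-1})<0$. Since $P_*(f)<0$, there is $\gamma>0$ with $\bar f(w)+\bar f(w^{-1})\le-\gamma|w|$ for cyclically reduced $w$. So $w$ is contracting if its cyclic length exceeds $|\mathsf q(w)|/\gamma$.

Fix a commutator $z_0\ne1$ of two elements of $K$. For $c_0\ne1$ and any $g$ we have $|\mathsf q(c_0gz_0g^{-1})-\mathsf q(c_0)|\le2\Delta$. For suitable long $g$, the element $c_0gz_0g^{-1}$ is therefore contracting, and its cyclic reduction involves every generator. We use this twice.

First, taking $c_0=z_0$, we find for each $b\in B$ a contracting, cyclically reduced word $z_b\in[K,K]$ which ends with $b$.

Second, after renumbering $b_2,\dots,b_d$ and putting $a:=b_2$, there is $c_0\in a[K,K]$ with $|\mathsf q(c_0)|>2\Delta$. Indeed, if $\mathsf q$ is a homomorphism, then $\Delta=0$ and $\mathsf q(b_j)\ne0$ for some $j\ge2$. Otherwise $\mathsf q$ is unbounded on $[K,K]$, since $F/[K,K]$ is amenable. So we obtain
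\[
\text{a contracting element }c\in a[K,K]\text{ with }\mathsf q(c)\ne0 .
\]
Let $\chi:F\to\Z$ be the exponent sum of $a$ in the new basis, and put $K_0:=K\cap\ker\chi$. If $P(f,K_0)=0$ we are done, so we assume that $P(f,K_0)\ne0$.

\subsubsection*{Step 2: a subgroup with drift}
We construct $M\lhd F$, $p\in\N$ and a finitely generated non-cyclic subgroup $H\subset M\cap K$ such that
\begin{equation}\label{eq:seed}
c^p\in M,\qquad P(f,M\cap K_0)<0\le P(f,H).
\end{equation}
If $P(f,K_0)<0$, we take $M=F$ and $p=1$ and apply Lemma \ref{lem:basic}(1) to $K$. So assume that $P(f,K_0)>0$. The same lemma gives a core graph $\Gamma_0$ with $\pi_1(\Gamma_0)\subset K_0$ and $P(f,\Gamma_0)>0$.

Let $\mathcal G$ be the family of graphs obtained from finite connected covers of $\Gamma_0$ by replacing each edge $e$, with label $b$ say, by an arc labelled $bz_b^{k_e}$, where $k_e\ge0$. These are core graphs with fundamental group in $K_0$. The function $h$ is bounded on their readable words, uniformly over $\mathcal G$. So some fixed reduced word $w_0$ is readable in none of them.

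Let $\tilde c$ be a cyclically reduced conjugate of $c^{\pm1}$ with $\bar f(\tilde c)>\bar f(\tilde c^{-1})$. Put
\[
\gamma_1:=-\bar f(\tilde c),\qquad\gamma_2:=-\tfrac12\bigl(\bar f(\tilde c)+\bar f(\tilde c^{-1})\bigr),
\]
so that $0<\gamma_1<\gamma_2$. Since $\chi(\tilde c)=\pm1$, there is $\tau\in\R$ such that $f':=f+\tau\chi$ satisfies $f'(\tilde c^{\,m})\le-\gamma_2|m|+D$ for all $m\ne0$. Note that $P_*(f')=P_*(f)$.

For $\Gamma\in\mathcal G$ and $k\in\N$ we define a core graph $\Gamma^k$. For each vertex of $\Gamma$ and each letter $b\in B\cup B^{-1}$ that cannot be read from it, attach a \emph{stem} labelled $bb'$ which ends in a cycle labelled $\tilde c^{\,k}$. Here the letter $b'$ is chosen so that $bb'\tilde c\,(bb')^{-1}$ is reduced. We have $\pi_1(\Gamma^k)\subset K$. In the following four claims, $v$ ranges over a fixed bounded interval containing the pressures of all these graphs in its interior.

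\smallskip
(a) \emph{For each $\epsilon>0$ there is $\Gamma\in\mathcal G$ with $-\epsilon\le P(f,\Gamma)<0$.}

Start with a cover of $\Gamma_0$ of girth at least $g$, and raise the numbers $k_e$ one at a time. To compute pressure it suffices to use paths between vertices of the cover. A reduced path of length $n$ crosses a given arc at most $n/g+1$ times. Raising $k_e$ by one changes $f-v|\cdot|$ by a bounded amount per crossing. So each step changes the pressure by at most $C/g$, with $C$ independent of the cover. Initially the pressure is positive. Since the $z_b$ are contracting, it is negative once all $k_e$ are large. Choosing $g\ge C/\epsilon$ proves (a).

\smallskip
(b) \emph{For each $k$ there is $\epsilon_k'>0$ with $P(f,\Gamma^k)\ge P(f,\Gamma)+\epsilon_k'$ for all $\Gamma\in\mathcal G$.}

Consider a reduced path in $\Gamma$ and an interior position on it. Choose a letter which is neither the inverse of the preceding letter nor equal to the following one. Extend it to a reduced word of length $|w_0|+2$ ending with $w_0$, and follow this word until it leaves $\Gamma$. Then run along the stem, go once round the cycle, and return by the same route. This detour has length bounded independently of $\Gamma$.

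Inserting detours at any set of positions gives a reduced path in $\Gamma^k$. Deleting the cycles and reducing recovers the original path, and the positions are then recovered by comparison from the left. Each detour multiplies the weight $\e^{f-v|\cdot|}$ by at least a constant $\rho>0$. So (b) holds with $\epsilon_k'=\log(1+\rho)$.

\smallskip
(c) \emph{If $P(f,\Gamma)<0$, then $P(f,\Gamma^k)<0$ for all large $k$.}

A reduced closed path in $\Gamma^k$, based in $\Gamma$, has a label of the form
\begin{equation}\label{eq:path}
y_0\,\tilde c^{\,km_1}\,y_1\cdots\tilde c^{\,km_j}\,y_j\qquad(m_i\ne0),
\end{equation}
where the $y_i$ label reduced paths in the union of $\Gamma$ and the stems. For small $\epsilon>0$, the sum of $\e^{f+\epsilon|\cdot|}$ over all such paths $y_i$ is finite. The sum of the same function over the words $\tilde c^{\,km}$, $m\ne0$, tends to $0$ as $k\to\infty$. So for large $k$ the sum over all paths \eqref{eq:path} is dominated by a convergent geometric series.

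\smallskip
(d) \emph{There is $k_0$, independent of $\Gamma$, such that if $k\ge k_0$ and $P(f,\Gamma^{k+1})<0$, then $P(f',\Gamma^k)<0$.}

Choose $\epsilon>0$ with $P(f,\Gamma^{k+1})<-\epsilon$ and $\epsilon|\tilde c|\le(\gamma_2-\gamma_1)/2$. Map the path \eqref{eq:path} to the path in $\Gamma^{k+1}$ obtained by replacing each $\tilde c^{\,km_i}$ by $\tilde c^{\,k+1}$. We have $\chi(y_0\cdots y_j)=0$. So the sum of $\e^{f'+\epsilon|\cdot|}$ over a fibre of this map is at most the value of $\e^{f+\epsilon|\cdot|}$ on the image, multiplied by
\[
\Bigl(\e^{6D+\gamma_1(k+1)}\sum_{m\ne0}\e^{-(\gamma_1+\gamma_2)k|m|/2}\Bigr)^{j}.
\]
Since $\gamma_2>\gamma_1$, this factor is at most $1$ for $k\ge k_0$. Hence $P(f',\Gamma^k)\le-\epsilon$.

\smallskip
By (a) and (b) there is $\Gamma\in\mathcal G$ with $P(f,\Gamma)<0\le P(f,\Gamma^{k_0})$. By (c) there is a largest $k\ge k_0$ with $P(f,\Gamma^k)\ge0$, and by (d) it satisfies $P(f',\Gamma^k)<0$. Proposition \ref{prop:fill}, applied to $f'$ and $\Gamma^k$, gives $M\lhd F$ such that $P(f',M)<0$ and $H:=\pi_1(\Gamma^k,o)\cap M$ has finite index in $\pi_1(\Gamma^k,o)$. In particular, $M$ contains a positive power of $c$. Since $f=f'$ on $K_0$, we have proved \eqref{eq:seed}.

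\subsubsection*{Step 3: infinitely many admissible homomorphisms}
We construct a normal subgroup $T\lhd F$ with $T\subset M\cap K$, admissible homomorphisms $\chi_j:T\to\Z$, and elements $\omega_j\in T$, for $j\in\N$, such that
\begin{equation}\label{eq:classes}
\chi_i(\omega_j)\ne0\iff i=j,\qquad\text{and }\bigcap_j\ker\chi_j\text{ contains a subgroup of finite index in }H .
\end{equation}

The rotations through $\pi/2$ about the vertices of a hyperbolic triangle with all angles $\pi/4$ have product $1$, when suitably oriented. So there are rotations $X,Y\in\mathrm{PSL}_2(\R)$ through the angle $2\pi/4p$ such that $X^pY^p$ has order $4$. Let $F(x,y)$ be free on $x,y$, and let $\mathcal R$ be the kernel of the homomorphism given by $x\mapsto X$, $y\mapsto Y$.

Lift the actions of $X$ and $Y$ on the boundary circle $\R/\Z$ to $\R$, in such a way that their $4p$-th powers are the translation by $1$. Each $w\in\mathcal R$ then acts on $\R$ as translation by an integer $\mathrm{tr}(w)$. Let $\eta(w)$ be $4p\,\mathrm{tr}(w)$ minus the total exponent sum of $w$. Then $\eta:\mathcal R\to\Z$ is a homomorphism, it is invariant under conjugation by $F(x,y)$, and $|\eta(w)|\le C|w|$. Moreover,
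\[
\eta(x^{4p})=\eta(y^{4p})=0,\qquad\eta\bigl((x^py^p)^4\bigr)\ne0 .
\]
The last assertion holds because $X^pY^p$ has order $4$, so that $\mathrm{tr}((x^py^p)^4)$ is odd.

The group $K$ is free on the elements $b_1^ib_jb_1^{-i}$ with $i\in\Z$ and $j\ge2$. Put $a_i:=b_1^iab_1^{-i}$. Choose $n$ such that $c$ and $H$ lie in the subgroup $K_{[n]}$ generated by the basis elements with $|i|\le n$. For $i\in\Z$ and $k>2n$, let $\rho_{i,k}:K\to F(x,y)$ send $a_i$ to $x$, $a_{i+k}$ to $y$, and all other basis elements to $1$. Define
\[
T:=\{w\in M\cap K:\rho_{i,k}(w)\in\mathcal R\text{ for all }i\in\Z,\ k>2n\},\qquad
\chi_{k-2n}:=\sum_{i\in\Z}\eta\circ\rho_{i,k}.
\]
Conjugation by an element of $K$ conjugates each $\rho_{i,k}(w)$, and conjugation by $b_1$ shifts the index $i$. So $T$ is normal in $F$ and each $\chi_j$ is invariant. For fixed $k$, each letter $a_i^{\pm1}$ affects only two terms of the sum. So each $\chi_j$ is admissible.

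A conjugate of $K_{[n]}$ by a power of $b_1$ contains at most one of $a_i$ and $a_{i+k}$. On such a conjugate, $\rho_{i,k}$ therefore depends only on exponent sums. This has two consequences.

First, the elements of $H$ whose exponent sums in the basis of $K$ are all divisible by $4p$ lie in $T$ and in every $\ker\chi_j$. They form a subgroup of finite index in $H$.

Second, since $c\in a[K,K]$, the element $c^{(j)}:=b_1^jcb_1^{-j}$ has the same image as $a_j$ under every $\rho_{i,k}$. Put $\omega_{k-2n}:=\bigl(c^p(c^{(k)})^p\bigr)^4\in M\cap K$. Its image under $\rho_{0,k}$ is $(x^py^p)^4$. Its image under every other $\rho_{i,k'}$ is $1$, $x^{4p}$ or $y^{4p}$. This proves \eqref{eq:classes}.

\subsubsection*{Step 4: relaxing the constraint}
For $j\ge0$ put $T_j:=\bigcap_{i>j}\ker\chi_i$. By \eqref{eq:seed} and \eqref{eq:classes} we have $P(f,T_0)\ge0$. If equality holds we are done, so we assume that $P(f,T_0)>0$.

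We construct integer combinations $\Psi_j$ of $\chi,\chi_1,\dots,\chi_j$ such that the normal subgroups $N^{(j)}:=T_j\cap\ker\Psi_j$ increase and have negative pressure, with $P(f,N^{(j)})>-1/j$ for $j\ge1$. We start with $\Psi_0:=\chi$, for which $P(f,N^{(0)})<0$ by \eqref{eq:seed}.

Given $\Psi_j$, consider the admissible homomorphism $(\Psi_j,\chi_{j+1}):T_{j+1}\to\Z^2$. Its kernel is $N^{(j)}$. It has rank two: $\Psi_j$ does not vanish on $T_j$, because $P(f,T_j)>0$, while $\chi_{j+1}$ vanishes on $T_j$ but not at $\omega_{j+1}\in T_{j+1}$. Let $p_j:\R^2\to\R$ be the function given by Lemma \ref{lem:legendre}. Then $\min p_j<0<p_j(0)$.

The minimum of $p_j$ on a line through $0$ depends continuously on the line, because $p_j$ is continuous and tends to $\infty$. This minimum is negative for some line. It is positive for a line which avoids the compact convex set $\{p_j\le0\}$. So there is a rational line $\R(m_1,m_2)$, with $m_1,m_2\in\Z$, on which the minimum lies in $(-1/(j+1),0)$. Put $\Psi_{j+1}:=m_1\Psi_j+m_2\chi_{j+1}$. Then $N^{(j+1)}\supset N^{(j)}$, and by the case $m=1$ of Lemma \ref{lem:legendre}, $P(f,N^{(j+1)})$ equals this minimum.

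By Lemma \ref{lem:basic}(1), the non-trivial normal subgroup $N:=\bigcup_jN^{(j)}$ satisfies $P(f,N)=0$. This proves Proposition \ref{prop:nonsym}. \qed

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:P}]
By Lemma \ref{lem:basic}(2), all values lie in the stated interval, and $N=F$ gives the right endpoint. Let $P_*(f)<v<P(f)$. If $f-\check f$ is bounded, then $v$ is attained by Proposition \ref{prop:sym} and the intermediate value theorem. Otherwise, apply Proposition \ref{prop:nonsym} to $f-v|\cdot|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Put $f_{\beta,u}(w):=\beta S_w\psi+uS_w\zeta$. The quotient $S_w\zeta/|w|$ lies between two negative constants. So $P(f_{\beta,u},N)$ and $P_*(f_{\beta,u})$ are continuous and strictly decreasing in $u$, with slopes bounded away from zero uniformly in $N$. Their zeros are $t_N(\beta)$ and $t_*(\beta)$. By Theorem \ref{thm:P}, a number $u$ equals $t_N(\beta)$ for some non-trivial $N\lhd F$ if and only if $P_*(f_{\beta,u})<0\le P(f_{\beta,u})$. This is the condition $t_*(\beta)<u\le t(\beta)$. The statement about dimensions follows from the case $\beta=0$ and \eqref{eq:dim}.
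\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take the family of Theorem \ref{thm:chain} with $N_0=\{1\}$. By Proposition \ref{prop:sym} and the bound on the slopes, $t_{N_s}(\beta)$ is continuous in $s$ and tends to $t(2\beta)/2$ as $s\to0$. The functions $t_{N_s}$ are convex, so both statements hold locally uniformly in $\beta$.

By Theorem \ref{thm:A}, we have $t(2\beta)/2<t_N(\beta)\le t(\beta)$ for every non-trivial $N\lhd F$. Since $-\alpha$ is an interior point of $t'(\R)$, the function $t(2\beta)/2+\alpha\beta$ tends to $\infty$ as $|\beta|\to\infty$. Its minimum is $\mathrm d(\alpha)/2$. So the infimum in \eqref{eq:mf} is attained in a compact interval which does not depend on $N$. It follows that $\mathrm d(\alpha)/2<\mathrm d_N(\alpha)\le\mathrm d(\alpha)$. It also follows that $\mathrm d_{N_s}(\alpha)$ is continuous in $s$ and tends to $\mathrm d(\alpha)/2$ as $s\to0$. Since $\mathrm d_{N_1}(\alpha)=\mathrm d(\alpha)$, every value in the interval is attained.
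\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cogrowth}]
The cogrowth of $F/N$ is $\e^{P(0,N)}$, so the first assertion is Theorem \ref{thm:P} for $f=0$.

For the second, let $d=k$ and let $\mu$ be the uniform probability measure on $B$. Let $N_0\in\mathcal C$ be the kernel of the natural map onto the free product of $k$ copies of $\Z/2\Z$. Along the family of Theorem \ref{thm:chain}, $\|\mu\|_{N_s}$ moves continuously from $2\sqrt{k-1}/k$ to $1$. Let $M$ be the kernel of $F\to(\Z/2\Z)^k$. By \eqref{eq:tensor}, applied to a constant vector, we have $\|\mu\|_{N_s\cap M}=\|\mu\|_{N_s}$. In $F/(N_s\cap M)$ the generators are $k$ distinct involutions, so this number is the spectral radius of a $k$-regular Cayley graph.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:schottky}]
Identify $G$ with $F$, and let $l(w)$ be the hyperbolic distance from a base point to its image under $w$. The orbit map is a quasi-isometric embedding. So $l$ is comparable to the word length and, by the Morse lemma, quasi-additive. Moreover, $l=\check l$. The zero of $u\mapsto P(-ul,N)$ is $\delta(N)$, and the zero of $u\mapsto P_*(-ul)$ is $\delta(G)/2$. We conclude from Theorem \ref{thm:P} as in the proof of Theorem \ref{thm:A}.
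\end{proof}

\begin{thebibliography}{CLWY}

\bibitem[BO]{BO} C. Bodart and D. Osin, \emph{Finitely presented groups with transcendental spectral radius}, arXiv:2404.17840.

\bibitem[BMT]{BMT} P. Bonfert-Taylor, K. Matsuzaki and E. C. Taylor, \emph{Large and small covers of a hyperbolic manifold}, J. Geom. Anal. \textbf{22} (2012), 455--470.

\bibitem[Br]{Br} R. Brooks, \emph{The bottom of the spectrum of a Riemannian covering}, J. Reine Angew. Math. \textbf{357} (1985), 101--114.

\bibitem[Ca]{Cal} D. Calegari, \emph{scl}, MSJ Memoirs 20, Mathematical Society of Japan, 2009.

\bibitem[Co]{C} J. M. Cohen, \emph{Cogrowth and amenability of discrete groups}, J. Funct. Anal. \textbf{48} (1982), 301--309.

\bibitem[CLWY]{CLWY} R. Coulon, M. Louvaris, D. T. Wise and G. Yehuda, \emph{On the growth spectrum of hyperbolic groups}, arXiv:2607.02147.

\bibitem[DOT]{DOT} S. Dey, H. Oh and K. Tsouvalas, \emph{Directional growth of coamenable normal subgroups: counterexamples and rigidity}, arXiv:2606.01459.

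\bibitem[DS]{DS} R. Dougall and R. Sharp, \emph{Anosov flows, growth rates on covers and group extensions of subshifts}, Invent. Math. \textbf{223} (2021), 445--483.

\bibitem[FS]{FS} K. Falk and B. O. Stratmann, \emph{Remarks on Hausdorff dimensions for transient limit sets of Kleinian groups}, Tohoku Math. J. \textbf{56} (2004), 571--582.

\bibitem[Gr]{G} R. I. Grigorchuk, \emph{Symmetrical random walks on discrete groups}, in: Multicomponent random systems, Dekker, 1980, 285--325.

\bibitem[GH]{GH} R. Grigorchuk and P. de la Harpe, \emph{On problems related to growth, entropy, and spectrum in group theory}, J. Dynam. Control Systems \textbf{3} (1997), 51--89.

\bibitem[Ha]{H} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979), 279--293.

\bibitem[Ja]{J} J. Jaerisch, \emph{Conformal fractals for normal subgroups of free groups}, Conform. Geom. Dyn. \textbf{18} (2014), 31--55; arXiv:1203.4301.

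\bibitem[JM]{JM} J. Jaerisch and K. Matsuzaki, \emph{Growth and cogrowth of normal subgroups of a free group}, Proc. Amer. Math. Soc. \textbf{145} (2017), 4141--4149.

\bibitem[KP]{KP} M. Kassabov and I. Pak, \emph{Monotone parameters on Cayley graphs of finitely generated groups}, arXiv:2404.10870.

\bibitem[Ke]{K} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. \textbf{92} (1959), 336--354.

\bibitem[LWY]{LWY} M. Louvaris, D. T. Wise and G. Yehuda, \emph{On the spectral radius of the non backtracking matrix of the configuration model}, arXiv:2404.07321.

\bibitem[PPS]{PPS} F. Paulin, M. Pollicott and B. Schapira, \emph{Equilibrium states in negative curvature}, Ast\'erisque \textbf{373} (2015).

\bibitem[Ro]{R} T. Roblin, \emph{Un th\'eor\`eme de Fatou pour les densit\'es conformes avec applications aux rev\^etements galoisiens en courbure n\'egative}, Israel J. Math. \textbf{147} (2005), 333--357.

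\bibitem[Sa]{Sa} M. Sapir, \emph{The rapid decay property and centroids in groups}, J. Topol. Anal. \textbf{7} (2015), 513--541.

\bibitem[Sd]{St} M. Stadlbauer, \emph{An extension of Kesten's criterion for amenability to topological Markov chains}, Adv. Math. \textbf{235} (2013), 450--468.

\bibitem[Sl]{Sta} J. R. Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983), 551--565.

\bibitem[TZ]{TZ} O. Tamuz and T. Zheng, \emph{On the spectrum of asymptotic entropies of random walks}, arXiv:1903.01312.

\bibitem[Ti]{T} \'A. Tim\'ar, \emph{Density of growth rates of subgroups of a free group -- an alternative proof}, arXiv:2601.12620.

\end{thebibliography}

\end{document}
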